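\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Connected subgraphs and the Biggs-Merino polynomial]{Positive correlation in random connected subgraphs and roots of the Biggs-Merino polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Biggs-Merino polynomial of a graph counts recurrent sandpiles by level. By Merino's Theorem it is also the partition function of the connected spanning subgraphs. We settle two problems about this model. First, we construct a simple cubic graph with two edges that are positively correlated in the uniform connected spanning subgraph. This disproves a conjecture of Grimmett and Winkler, as well as the conjecture that edges are negatively correlated in every random-cluster measure with $q<1$. Second, we show that the roots of all-terminal reliability polynomials are unbounded. In fact, the roots coming from simple cubic graphs are dense in the complex plane.
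\end{abstract}

\maketitle

\section{Introduction}

How much of the good behavior of spanning trees is inherited by connected spanning subgraphs?
Any two edges of a random spanning tree are negatively correlated, and the generating polynomial of spanning trees has no zeros when all its variables lie in a common open half-plane through the origin.
Both facts have led to conjectures about connected subgraphs.
We show that the first fact does not carry over, and that no zero-free open region survives from the second.

Let $G=(V,E)$ be a finite connected loopless graph. We call $A\subseteq E$ \emph{connected} if the graph $(V,A)$ is connected.
The \emph{Biggs-Merino polynomial} $\B(G;y)$, which Chan~\cite{Chan} studied for all strongly connected digraphs, enumerates the recurrent configurations of the abelian sandpile model by their number of chips.
In the normalization of \cite{Chan}, Merino's Theorem~\cite{Mer} says that
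\begin{equation}\label{eq:merino}
\B(G;y)=y^{|E|}\,\mathcal T(G;1,y)=y^{|E|}\sum_{A\text{ connected}}(y-1)^{|A|-|V|+1},
\end{equation}
where $\mathcal T$ is the Tutte polynomial.
Thus $\B(G;1)$ counts spanning trees and $\B(G;2)$ counts connected spanning subgraphs.

Put $y=1/(1-p)$. Up to powers of $p$ and $1-p$, the polynomial \eqref{eq:merino} becomes the \emph{reliability polynomial}
\[
\operatorname{Rel}(G;p):=\sum_{A\text{ connected}}p^{|A|}(1-p)^{|E\setminus A|}.
\]
For $0<p<1$, let $\mu_{G,p}$ be the probability measure on connected sets that is proportional to the terms of this sum.
It is bond percolation conditioned on being connected, and $\mu_{G,1/2}$ is the uniform measure.

Grimmett and Winkler~\cite{GW} conjectured that $\mu=\mu_{G,1/2}$ satisfies
\begin{equation}\label{eq:nc}
\mu(e\in A,\ f\in A)\leq \mu(e\in A)\,\mu(f\in A)
\end{equation}
for every $G$ and all distinct edges $e,f$.
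This is a limiting case of a conjecture on the \emph{random-cluster measure} $\phi_{G,p,q}$, which gives each $A\subseteq E$ a probability proportional to $p^{|A|}(1-p)^{|E\setminus A|}q^{k(A)}$. Here $k(A)$ is the number of components of $(V,A)$.
For $q\geq1$ the FKG inequality gives positive correlation.
For $q<1$ it is a long-standing conjecture that \eqref{eq:nc} holds; see \cite{Pem}, \cite[Section~3.9]{Gri} and \cite{Wag08}.

Inequality \eqref{eq:nc} is known for series-parallel graphs \cite{SW,Wag08}, and Br\"and\'en and Huh~\cite{BH} proved it for all graphs with an extra factor $2$ on the right.
Its analogue for matroids fails already for the bases of a binary matroid~\cite{SeW}, but that example does not come from a graph.
Our main result is that both conjectures are false.

\begin{theorem}\label{t:correlation}
For every $p\in(0,1)$ there is a connected simple cubic graph $G$ with distinct edges $e,f$ such that
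\[
\mu_{G,p}(e\in A,\ f\in A)>\mu_{G,p}(e\in A)\,\mu_{G,p}(f\in A).
\]
\end{theorem}

Since $\phi_{G,p,q}$ converges to $\mu_{G,p}$ as $q\to0$, we obtain the following.

\begin{corollary}\label{c:cluster}
For every $p\in(0,1)$ there are $q_0>0$, a simple cubic graph $G$, and two edges of $G$ that have strictly positive covariance under $\phi_{G,p,q}$ for all $q\in(0,q_0)$. \qed
\end{corollary}

We turn to the roots.
Brown and Colbourn~\cite{BC} conjectured that all roots of $\operatorname{Rel}(G;p)$ lie in the disc $|1-p|\leq1$, and they showed that the roots of multigraphs are dense in this disc.
Buys~\cite{Buys} proved the density statement for simple graphs.
Wagner~\cite{Wag00} proved the conjecture for series-parallel graphs, but Royle and Sokal~\cite{RS} found roots with $|1-p|\approx1.04$.
Brown and Mol~\cite{BM} reached $|1-p|\approx 1.11$, and they used Merino's Theorem to prove an upper bound that is linear in $|V|$.
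Further roots outside the disc were found by Bencs, Piombi, and Regts~\cite{BPR}.
These works leave open whether the roots are bounded by an absolute constant.

\begin{theorem}\label{t:roots}
As $G$ ranges over connected simple cubic graphs, the roots of $\B(G;y)$ form a dense subset of $\C$.
The same therefore holds for the roots of $\operatorname{Rel}(G;p)$.
\end{theorem}

For comparison, chromatic roots are also dense in $\C$ \cite{Sok04}, but they are bounded on graphs of bounded degree~\cite{Sok01}.

Both proofs use graphs whose edges are subdivided into long paths.
To leading order such a graph behaves like an electrical network.
The next order counts subgraphs with exactly one cycle, and by \eqref{eq:merino} it is governed by the mean level of a recurrent sandpile (see \cite{KW}).
We use balanced networks, in which many edges carry no current.
These edges are invisible to the leading order, and we arrange them to make the next order misbehave.

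The rest of the paper has the following plan.
Section~\ref{s:networks} reviews weighted networks and proves a lemma that lets us work with graphs of degree three.
Section~\ref{s:forests} exhibits a failure of monotonicity for rooted spanning forests.
We deduce Theorem~\ref{t:correlation} from it in Section~\ref{s:correlation}, and we prove Theorem~\ref{t:roots} in Section~\ref{s:roots}.
Section~\ref{s:questions} collects some questions.

\section{Review of weighted networks}\label{s:networks}

A graph is \emph{subcubic} if all its degrees are at most $3$.
It is enough to prove both theorems for connected simple subcubic graphs.
Indeed, let $K_4'$ be $K_4$ with one edge subdivided.
Join each vertex of degree $d<3$ by bridges to $3-d$ new copies of $K_4'$, using the vertex of degree $2$ in each copy.
The result is simple and cubic.
This operation multiplies $\B(G;y)$ by a polynomial, and it does not change the joint law of the old edges under $\mu_{G,p}$.

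\subsection{Resistances}
A \emph{network} is a graph in which each edge $e$ has a \emph{resistance} $r_e\in\C$.
The \emph{weight} of $A\subseteq E$ is $w(A):=\prod_{e\notin A}r_e$.
A \emph{source} is a vector $\xi\in\C^V$ whose entries sum to zero.
If $(V,A)$ has exactly two components, then $\xi(A)^2$ denotes the square of the sum of $\xi$ over either component.

\begin{definition}[Effective resistance]
For a network $G$ and a source $\xi$, let
\[
P(G):=\sum_{k(A)=1}w(A),\qquad S_G(\xi):=\sum_{k(A)=2}w(A)\,\xi(A)^2 .
\]
If $P(G)\neq0$, let $R_G(\xi):=S_G(\xi)/P(G)$.
We write $S_G(s,t)$ and $R_G(s,t)$ when $\xi=\one_s-\one_t$.
\end{definition}

Suppose that all resistances equal $1/(y-1)$. Then \eqref{eq:merino} gives
\begin{equation}\label{eq:BP}
\B(G;y)=y^{|E|}(y-1)^{|E|-|V|+1}P(G).
\end{equation}
If all resistances equal $(1-p)/p$, then $\mu_{G,p}(A)=w(A)/P(G)$ for connected $A$.

We will use the standard \emph{substitution rule} (see for example \cite{Sok04}).
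Let $D$ be a network with terminals $s,t$ and with $P(D)\neq0$, and suppose that an edge of $G$ is replaced by a copy of $D$.
Let $\xi$ be a source supported on $V(G)$.
Then $P$ and $S(\xi)$ of the new network are $P(D)$ times those of $G$, where the edge is given resistance $R_D(s,t)$.
The reason is that, in every nonzero term, the copy of $D$ is either connected or split into two components separating $s$ from $t$.

Direct computation gives three more rules.
Resistances in series add.
A bundle of $k$ parallel edges of resistance $x$ has effective resistance $x^k/((1+x)^k-x^k)$.
A cycle has $P=1+\sum_e r_e$.

The classical effective resistance is the leading part of $R_G$.
Let $\overline P(G)$ and $\overline S_G(\xi)$ be the sums above restricted to forests.
The number $\overline P(G)$ is the determinant of the quadratic form $\sum_e r_eI_e^2$ on the cycle space.
So if $\overline P(G)\neq0$, then Kirchhoff's laws determine a unique \emph{current} $I$ with net outflow $\xi(v)$ at each vertex $v$.
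The formulas of Kirchhoff and Rayleigh state that
\begin{equation}\label{eq:kirchhoff}
\frac{\overline S_G(\xi)}{\overline P(G)}=\sum_e r_eI_e^2,
\qquad
\frac{\partial}{\partial r_e}\,\frac{\overline S_G(\xi)}{\overline P(G)}=I_e^2 .
\end{equation}
These are identities of rational functions, so they hold for complex resistances.

\subsection{Small networks inside a large one}
Let the vertex set of a connected network $G$ be partitioned into parts that induce fixed networks $Y_1,\ldots,Y_h$ with $P(Y_i)\neq0$.
A part may be a single vertex.
The edges between different parts are called \emph{external}.
Let $G_0$ be obtained by shrinking each part to one vertex.
A source on $G$ gives a source on $G_0$ by summing over the parts, and we denote both by the same letter.

\begin{lemma}\label{l:contract}
Fix a source $\xi$ on $G$.
Give each external edge $e$ the resistance $L\hat r_e$, where $(\hat r_e)$ ranges over a compact set on which $\overline P(G_0)\neq0$.
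Let $I$ be the current in $G_0$ with source $\xi$.
For $v\in V(G)$, let $\eta(v)$ be $\xi(v)$ minus the net outflow of $I$ along the external edges at $v$.
Then $P(G)\neq0$ for all large $L$, and
\[
R_G(\xi)=R_{G_0}(\xi)+\sum_{i=1}^hR_{Y_i}(\eta|_{Y_i})+O(1/L)\qquad(L\to\infty).
\]
\end{lemma}

\begin{proof}
The non-external edges of a set $A$ split $V(G)$ into components. This gives a partition $\pi$ that refines the partition into parts.
Let $G_\pi$ be the network formed by the external edges after each block of $\pi$ is shrunk to a vertex.
Write $P_\pi:=P(G_\pi)$ and $S_\pi:=S_{G_\pi}(\xi)$, and write $P_0,S_0$ for the same quantities of $G_0$.

Let $g$ be the cycle rank of $G_0$.
If $\pi$ has $h+d$ blocks, then $P_\pi$ has degree at most $g-d$ in the external resistances, and $S_\pi$ has degree at most $g-d+1$.
Their homogeneous parts of these degrees are $\overline P_\pi$ and $\overline S_\pi$.
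Grouping the sets $A$ according to $\pi$ gives
\[
\frac{P(G)}{\prod_i P(Y_i)}=P_0+\sum_\pi a_\pi P_\pi+O(L^{g-2}),\qquad
\frac{S_G(\xi)}{\prod_i P(Y_i)}=S_0+\sum_\pi a_\pi S_\pi+O(L^{g-1}).
\]
Here $\pi$ runs over the partitions that split one part $Y_i$ into two blocks $U_\pi,U_\pi'$ and leave the other parts whole.
The number $a_\pi P(Y_i)$ is the total weight of the subgraphs of $Y_i$ with these two components.
Since $|P_0|$ has exact order $L^g$, we get $P(G)\neq0$ for large $L$, and
\begin{equation}\label{eq:firstorder}
R_G(\xi)=\frac{S_0}{P_0}+\sum_\pi a_\pi\,
\frac{\overline S_\pi\overline P_0-\overline S_0\overline P_\pi}{\overline P_0^{\,2}}+O(1/L).
\end{equation}

Now add to $G_\pi$ an edge of resistance $z$ from $U_\pi$ to $U'_\pi$.
The new network has $\overline P=\overline P_0+z\overline P_\pi$ and $\overline S=\overline S_0+z\overline S_\pi$.
So the fraction multiplying $a_\pi$ in \eqref{eq:firstorder} is the derivative of $\overline S/\overline P$ at $z=0$.
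At $z=0$ the current on the external edges is $I$, and hence the current on the new edge is $\sum_{v\in U_\pi}\eta(v)$.
By \eqref{eq:kirchhoff}, the fraction is the square of this sum.
The partitions that split $Y_i$ therefore contribute $R_{Y_i}(\eta|_{Y_i})$.
\end{proof}

\section{Rooted spanning forests}\label{s:forests}

Let $H$ be a connected graph with \emph{conductances} $b_e>0$ on its edges and \emph{masses} $m_v\geq0$, not all zero, on its vertices.
An edge of conductance zero is regarded as absent.
We write $m(K)$ for the total mass of a subgraph $K$.

\begin{definition}[Susceptibility]
Choose a spanning forest $F$ of $H$ with probability proportional to
\begin{equation}\label{eq:forest}
\prod_{e\in F}b_e\prod_{K}m(K),
\end{equation}
where $K$ runs over the trees of $F$, including isolated vertices.
The \emph{susceptibility} of $H$ is $\chi(H):=\E\sum_Km(K)^2$.
\end{definition}

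One might expect that contracting an edge always gives larger trees than deleting it.
The goal of this section is to show that this is false.

\begin{proposition}\label{p:nonmonotone}
There is a simple graph $H$, with conductances and with all masses in $\{0,1/5\}$, that has an edge $f$ with the following properties.
Both ends of $f$ have mass zero, the graph $H\setminus f$ is connected, and
\[
\chi(H/f)<\chi(H\setminus f).
\]
\end{proposition}

\subsection{A complete graph with two types of vertices}
Let $N=2n$, and give the vertices of the complete graph $K_N$ signs $\sigma_v\in\{\pm1\}$, with $n$ vertices of each sign.
Put $m:=1/5$ and $\rho:=1-m=4/5$.
For $\lambda\in[-\rho,0]$, give every vertex mass $m$ and set
\begin{equation}\label{eq:b}
b_{uv}:=\frac{\rho+\lambda\sigma_u\sigma_v}{N}.
\end{equation}
Let $\chi_N(\lambda)$ be the resulting susceptibility, and write $\gamma(x):=x/(1-x)$.

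\begin{lemma}\label{l:meanfield}
Let $\psi(x):=2\gamma(x)+3\gamma(x)^2$. For fixed $\lambda\in[-\rho,0]$,
\[
\chi_N(\lambda)=N-\psi(\rho)-\psi(\lambda)+O(1/N).
\]
\end{lemma}

The first step of the proof is a version, for three paths, of the determinant formula for a branch in Wilson's algorithm~\cite{Wil}.

\begin{proof}
Let $W$ be the $N\times N$ matrix with entries \eqref{eq:b}, including those on the diagonal.
Its rows sum to $\rho$, so $\mathrm{Id}-W$ is the weighted Laplacian plus $m\,\mathrm{Id}$.
By the matrix-tree theorem, the weights \eqref{eq:forest} sum to $\det(\mathrm{Id}-W)$.
Hence
\[
\chi_N(\lambda)\det(\mathrm{Id}-W)=\sum_F\prod_{e\in F}b_e\sum_K m(K)^3\prod_{K'\neq K}m(K').
\]

Expand $m(K)^3$ as a sum of $m^3$ over ordered triples of vertices of $K$, with repetition allowed.
Let $T$ be the smallest subtree of $K$ that contains the triple.
Specifying the triple and $T$ is the same as specifying a vertex $c$ and an ordered triple of paths from $c$, possibly of length zero, that meet only at $c$.
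Given these data, the rest of $F$ is a forest in which each tree either contains exactly one vertex of $T$, or avoids $T$ and is weighted by its mass.
By the matrix-tree theorem, such forests have total weight $\det(\mathrm{Id}-W)_{T^c}$, the principal minor on the vertices outside $T$.
Jacobi's identity for complementary minors now gives
\begin{equation}\label{eq:steiner}
\chi_N(\lambda)=\sum_{c}\ \sum_{\text{three paths}}m^3\prod_{e\in T}b_e\cdot\det\big((\mathrm{Id}-W)^{-1}\big)_T .
\end{equation}

We interpret \eqref{eq:steiner} as an expectation.
Choose $c$ uniformly, and run three independent walks from $c$.
At a vertex $u$, a walk stops with probability $m$ and steps to $v$ with probability $W_{uv}$, where $v=u$ is allowed.
The lengths $\ell_1,\ell_2,\ell_3$ of the walks are independent, and $\ell_i\geq j$ has probability $\rho^j$.
Given the lengths, the walks are Markov chains with transition matrix $W/\rho$.
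They occupy $\tau:=1+\ell_1+\ell_2+\ell_3$ \emph{positions}, which we regard as the nodes of an abstract tree with three legs.
Let $\mathcal D$ be the event that the vertices at these positions are all distinct. Then
\begin{equation}\label{eq:walks}
\chi_N(\lambda)=N\,\E\Big[\one_{\mathcal D}\det\big((\mathrm{Id}-W)^{-1}\big)_T\Big].
\end{equation}

The matrix $(\mathrm{Id}-W)^{-1}-\mathrm{Id}$ has entries $(\gamma(\rho)+\gamma(\lambda)\sigma_u\sigma_v)/N$ and rank at most two. So on $\mathcal D$ we have
\begin{equation}\label{eq:det}
\det\big((\mathrm{Id}-W)^{-1}\big)_T=1+\frac{\tau\,(\gamma(\rho)+\gamma(\lambda))}{N}+O(\tau^2/N^2).
\end{equation}

Next condition on the lengths.
Since $W/\rho$ is symmetric and $c$ is uniform, two positions at distance $d\geq1$ in the abstract tree carry the same vertex with probability
\[
\frac1N\operatorname{tr}(W/\rho)^d=\frac{1+(\lambda/\rho)^d}{N}.
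\]
Reveal the positions one at a time, moving away from $c$.
If two given pairs of positions both coincide, then two specified positions must each repeat a specified earlier one.
All transition probabilities are at most $2/N$, so this has probability at most $4/N^2$.
By the Bonferroni inequalities,
\begin{equation}\label{eq:distinct}
\mathbb P(\mathcal D\mid\ell_1,\ell_2,\ell_3)=1-\frac1N\sum_{\text{pairs}}\big(1+(\lambda/\rho)^d\big)+O(\tau^4/N^2),
\end{equation}
where the sum is over unordered pairs of positions and $d$ is their distance.

All moments of $\tau$ are finite and do not depend on $N$. So \eqref{eq:walks}--\eqref{eq:distinct} give
\begin{equation}\label{eq:almost}
\chi_N(\lambda)=N+\sum_{x\in\{\rho,\lambda\}}\Big(\gamma(x)\,\E\tau-\E\sum_{\text{pairs}}(x/\rho)^d\Big)+O(1/N).
\end{equation}
We have $\E\tau=1+3\gamma(\rho)$.
A pair of positions either lies on one leg, where the center is counted as part of each leg, or consists of non-central positions on two different legs. Therefore
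\begin{align*}
\E\sum_{\text{pairs}}(x/\rho)^d
&=3\sum_{i\geq0,\,d\geq1}\rho^{i+d}(x/\rho)^d+3\sum_{i,j\geq1}\rho^{i+j}(x/\rho)^{i+j}\\
&=3\big(1+\gamma(\rho)\big)\gamma(x)+3\gamma(x)^2 .
\end{align*}
The summand in \eqref{eq:almost} thus equals $-2\gamma(x)-3\gamma(x)^2=-\psi(x)$.
\end{proof}

We have $\psi(-1/2)=-1/3$ and $\psi(-4/5)=-8/27$. By Lemma~\ref{l:meanfield},
\[
\chi_N(-1/2)-\chi_N(-4/5)\longrightarrow\frac1{27}\qquad(N\to\infty).
\]
The function $\chi_N$ is rational and has no pole in $[-\rho,0]$.
By the mean value theorem, we can fix $N$ and $\lambda\in(-4/5,-1/2)$ such that
\begin{equation}\label{eq:derivative}
\chi_N'(\lambda)>0 .
\end{equation}
For this $\lambda$, all the conductances \eqref{eq:b} are positive.

\subsection{Lowering $\lambda$ with a single edge}

\begin{proof}[Proof of Proposition~\ref{p:nonmonotone}]
Add to $K_N$ two vertices $\alpha,\beta$ of mass zero.
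Join $\alpha$ to the $n$ positive vertices and $\beta$ to the $n$ negative vertices, by edges of conductance $\delta>0$.
Finally add the edge $f=\alpha\beta$, whose conductance plays no role. This is the graph $H$.

The susceptibility of $K_N$ is a ratio $\chi=X/Z$.
Here $Z$ is the sum of the weights \eqref{eq:forest}, and $X$ is the same sum with the extra factor $\sum_Km(K)^2$.
Both are polynomials of degree at most one in each conductance.
Let $\Phi$ be either of them, and write $\partial_{uv}:=\partial/\partial b_{uv}$.
We compute the corresponding sums for $H\setminus f$ and $H/f$ as $\delta\to0$.

In a forest of $H\setminus f$ with nonzero weight, neither $\alpha$ nor $\beta$ is isolated.
The forests in which both are leaves contribute $n^2\delta^2\Phi$.
Suppose that one of them is a leaf and the other has exactly two neighbors $u,v$.
Delete the leaf, and replace the path through the other vertex by the edge $uv$.
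This gives a forest of $K_N$ that contains $uv$ and has the same tree masses, and each such forest arises $n$ times.
So these forests contribute $n\delta^3\partial_{uv}\Phi$.
All other forests contribute $O(\delta^4)$. The total is
\[
n^2\delta^2\Big(\Phi+\frac\delta n\sum_{u<v,\ \sigma_u=\sigma_v}\partial_{uv}\Phi+O(\delta^2)\Big).
\]
In $H/f$ there is one vertex of mass zero, and it is joined to all $2n$ vertices of $K_N$. The same argument gives the total
\[
2n\delta\Big(\Phi+\frac{\delta}{2n}\sum_{u<v}\partial_{uv}\Phi+O(\delta^2)\Big).
\]
Take the ratio of the expressions for $\Phi=X$ and $\Phi=Z$ in each case, and subtract. By \eqref{eq:b} and the chain rule,
\[
\chi(H/f)-\chi(H\setminus f)
=-\frac{\delta}{N}\sum_{u<v}\sigma_u\sigma_v\,\partial_{uv}\chi+O(\delta^2)
=-\delta\,\chi_N'(\lambda)+O(\delta^2).
\]
This is negative for small $\delta$, by \eqref{eq:derivative}.
\end{proof}

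\section{Proof of Theorem~\ref{t:correlation}}\label{s:correlation}

Fix $H$ and $f$ as in Proposition~\ref{p:nonmonotone}.
Let $N$ be the number of vertices of mass $m=1/5$, and let $M:=Nm$ be the total mass.
Fix $p\in(0,1)$ and put $r:=(1-p)/p$.
For a large integer $L$, define $\varepsilon>0$ by
\[
\exp(\varepsilon m/2)=1+\frac1{Lr}.
\]
Note that $\varepsilon$ has exact order $1/L$.

Let $J$ be either $H\setminus f$ or $H/f$.
We form a network $\widehat J$ by adding two vertices $s,t$ and joining each of them to every vertex of positive mass.
These $2N$ new edges are called \emph{arms}, and they get resistance $Lr$.
Each edge $g$ of $J$ gets resistance $L_gr$, where $L_g:=\lceil1/(r\varepsilon b_g)\rceil$.

\begin{lemma}\label{l:bridge}
As $L\to\infty$,
\[
R_{\widehat J}(s,t)=\frac{4}{\varepsilon M}-\frac12-\frac{\chi(J)}{2M^2}+O(\varepsilon).
\]
\end{lemma}

\begin{proof}
Divide all weights by the product of all resistances.
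Then a subgraph is weighted by the product of the reciprocal resistances of its own edges.
For an edge $g$ of $J$ this reciprocal is $c_g=\varepsilon b_g(1+O(\varepsilon))$.

Fix the set $F\subseteq E(J)$ used by a subgraph, and let $K$ run over the components of $(V(J),F)$.
The nonempty sets of arms from $K$ to $s$ have total weight $\exp(\varepsilon m(K)/2)-1$, and the same holds for $t$.
A subgraph is counted by $S_{\widehat J}(s,t)$ when each $K$ is attached to exactly one of $s,t$.
It is counted by $P(\widehat J)+S_{\widehat J}(s,t)$ when each $K$ is attached to at least one of them.
With our normalization, this gives
\begin{align*}
S_{\widehat J}(s,t)&=\sum_F\prod_{g\in F}c_g\prod_K2\big(\exp(\varepsilon m(K)/2)-1\big),\\
P(\widehat J)+S_{\widehat J}(s,t)&=\sum_F\prod_{g\in F}c_g\prod_K\big(\exp(\varepsilon m(K))-1\big).
\end{align*}

Let $\E_\varepsilon$ denote expectation when $F$ is chosen in proportion to its term in the first sum.
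That term equals
\[
\varepsilon^{|F|+k(F)}\big(1+O(\varepsilon)\big)\prod_{g\in F}b_g\prod_Km(K).
\]
We have $|F|+k(F)\geq|V(J)|$, with equality exactly for forests.
So the law of $F$ is within $O(\varepsilon)$ of the law given by \eqref{eq:forest}.

The two sums have the same vanishing terms. Dividing the second by the first gives
\[
1+\frac1{R_{\widehat J}(s,t)}
=\E_\varepsilon\prod_K\frac{1+\exp(\varepsilon m(K)/2)}2
=\exp\Big(\frac{\varepsilon M}4\Big)\,\E_\varepsilon\prod_K\cosh\frac{\varepsilon m(K)}4 .
\]
The logarithm of the right side is
\[
\omega=\frac{\varepsilon M}4+\frac{\varepsilon^2\chi(J)}{32}+O(\varepsilon^3).
\]
The lemma follows from $R_{\widehat J}(s,t)=1/(\exp(\omega)-1)=1/\omega-1/2+O(\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:correlation}]
Start with $H$, add the vertices $s,t$ and the arms, and add the edge $e=st$.
Replace each vertex, of degree $d$ say, by a path with $d$ vertices, and attach one of its edges to each vertex of this path.
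We call these the \emph{vertex paths}; they are chosen independently of $L$.
Now subdivide each arm into $L$ edges, and each edge $g\neq f$ of $H$ into $L_g$ edges.
The result is a connected simple subcubic graph $G$ that contains $e$ and $f$.
Give all its edges resistance $r$, and let $s',t'$ be the ends of $e$.

Conditioning $\mu_{G,p}$ on $f\notin A$ gives $\mu_{G\setminus f,p}$, and conditioning on $f\in A$ gives $\mu_{G/f,p}$. Both events have positive probability.
Let $G'$ be either $G\setminus f$ or $G/f$, and let $J$ be $H\setminus f$ or $H/f$ accordingly.
A connected set of $G'$ that contains $e$ either stays connected without $e$, or falls into two components separating $s'$ from $t'$. Hence
\begin{equation}\label{eq:odds}
\frac{\mu_{G',p}(e\in A)}{\mu_{G',p}(e\notin A)}=\frac{1+R_{G'\setminus e}(s',t')}{r}.
\end{equation}

By the substitution rule, we may replace each subdivided edge of $G'\setminus e$ by a single edge of resistance $Lr$ or $L_gr$.
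We then apply Lemma~\ref{l:contract} with the vertex paths as parts.
When $G'=G/f$, the two paths at the ends of $f$ together form one part.
The shrunken network is $\widehat J$.
Its current from $s$ to $t$ is $1/N$ along every arm and zero on every edge of $J$, since this flow satisfies Kirchhoff's laws.

It follows that $\eta$ vanishes on the parts at the ends of $f$, which meet no arm.
On every other part, $\eta$ is the same for both choices of $G'$ and does not depend on $L$.
So there is a constant $C$, common to both choices, such that
\[
R_{G'\setminus e}(s',t')=R_{\widehat J}(s,t)+C+O(1/L).
\]
By Lemma~\ref{l:bridge} and Proposition~\ref{p:nonmonotone},
\[
\lim_{L\to\infty}\Big(R_{(G/f)\setminus e}(s',t')-R_{(G\setminus f)\setminus e}(s',t')\Big)
=\frac{\chi(H\setminus f)-\chi(H/f)}{2M^2}>0 .
\]
For large $L$, equation \eqref{eq:odds} now gives
\[
\mu_{G,p}(e\in A\mid f\in A)>\mu_{G,p}(e\in A\mid f\notin A).
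\]
So $e$ and $f$ are positively correlated.
The reduction at the start of Section~\ref{s:networks} makes the graph cubic.
\end{proof}

\begin{remark}
The complements of the connected sets of $G$ are the independent sets of its cographic matroid.
So two elements of a regular matroid can be positively correlated in a uniform independent set.
By \eqref{eq:kirchhoff}, this cannot happen for a uniform basis of the same cographic matroid.
\end{remark}

\section{Proof of Theorem~\ref{t:roots}}\label{s:roots}

As in \cite{BPR}, we study roots through the effective weights of two-terminal graphs.

\begin{definition}[Gadget]
A \emph{gadget} is a connected simple subcubic graph $D$ with two distinct terminals $s,t$ of degree one.
We write $R_D(y)$ for $R_D(s,t)$ when every edge has resistance $1/(y-1)$.
\end{definition}

The function $R_D(y)$ is rational, and it is positive for $y>1$.
Gadgets joined in series form a gadget.
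Replacing the edges of a simple subcubic graph by gadgets gives a simple subcubic graph.

Suppose that Theorem~\ref{t:roots} is false.
Then some open disc $U$ contains no root of $\B(G;y)$ for any connected simple subcubic graph $G$.
After shrinking $U$ and taking complex conjugates if needed, we may assume that $U$ lies in the lower half-plane.
By \eqref{eq:BP}, every $R_D$ is holomorphic on $U$.
Fix $y_0\in U$, and put
\[
r:=\frac1{y_0-1},\qquad \Gamma:=\{R_D(y_0)\mid D\text{ is a gadget}\}.
\]
Then $\operatorname{Im}r>0$, the set $\Gamma$ contains $r$, and $\Gamma$ is closed under addition.
We will show that $\Gamma$ lies in a half-plane, and then build a gadget whose value lies outside it.

\subsection{Confining $\Gamma$ to a half-plane}

\begin{lemma}\label{l:hull}
The convex hull of $\Gamma$ does not contain $0$.
\end{lemma}

\begin{proof}
Suppose that $\sum_i a_iR_{D_i}(y_0)=0$ with all $a_i>0$.
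The rational function $\sum_i a_iR_{D_i}$ is not identically zero, as it is positive for $y>1$.
By Hurwitz's theorem, it still has a zero in $U$ when the $a_i$ are replaced by nearby rational numbers.
Clearing denominators and joining gadgets in series, we obtain a gadget $D$ such that $R_D$ is nonconstant and has a zero in $U$.
By the open mapping theorem, $R_D(y_1)=-1/\ell$ for some $y_1\in U$ and some integer $\ell\geq3$.
A cycle made of $\ell$ copies of $D$ has $P=P(D)^\ell(1+\ell R_D)$.
This vanishes at $y_1$, contrary to the choice of $U$.
\end{proof}

By Lemma~\ref{l:hull}, the set $\Gamma$ lies in a closed half-plane whose boundary passes through $0$.
Choose a continuous branch of the argument on this half-plane with $\arg r\in(0,\pi)$.
Let $\theta_-$ and $\theta_+$ be the infimum and supremum of the argument on $\Gamma$, so that $\theta_+-\theta_-\leq\pi$.
No two elements of $\Gamma$ lie on opposite rays, and $\Gamma$ is closed under addition.
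Hence the arguments of its elements are dense in $[\theta_-,\theta_+]$.

\begin{lemma}\label{l:functional}
There are $\theta\in\{\theta_-,\theta_+\}$, a choice of sign in $\Lambda(z):=\pm\operatorname{Im}(e^{-i\theta}z)$, and $x_0\in\Gamma$ such that
\[
\Lambda\leq0\text{ on }\Gamma\qquad\text{and}\qquad\Lambda(-e^{2i\theta}/x_0^2)>0 .
\]
\end{lemma}

\begin{proof}
We write $\varphi:=\arg x_0$.

If $\theta_+<\pi$, take $\theta=\theta_+$ and the plus sign.
The second condition reads $\sin(2\varphi-\theta)>0$.
Since $\theta\in(0,\pi)$, it holds when $\varphi$ is close to $\theta$.

If $\theta_+\geq\pi$, take $\theta=\theta_-$ and the minus sign.
Then $\theta\in[0,\pi)$, and the second condition reads $\sin(\theta-2\varphi)>0$.
It holds when $(\pi+\theta)/2<\varphi<\pi$, and this interval is contained in $[\theta_-,\theta_+]$.
\end{proof}

Fix $\theta$, $\Lambda$ and $x_0$ as in Lemma~\ref{l:functional}, and put $C_0:=4|r|+1$.
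Let $\Gamma_\theta$ be the set of elements of $\Gamma$ within distance $C_0+1$ of the ray $[0,\infty)\,e^{i\theta}$.
Note that $\Lambda\geq-(C_0+1)$ on $\Gamma_\theta$.

\begin{lemma}\label{l:ray}
The set $\Gamma_\theta$ is unbounded.
\end{lemma}

\begin{proof}
Let $x\in\Gamma$ satisfy $|x|\geq C_0$.
A gadget with value $x$ is not a single edge, so its terminals are not adjacent.
Put two copies of it in parallel, and add a pendant edge at each end.
This gives a gadget with value
\[
\mathsf h(x):=2r+\frac{x^2}{2x+1}=\frac x2+2r-\frac14+\frac1{4(2x+1)}.
\]
In particular $|\mathsf h(x)-x/2|\leq C_0/2$.

Now let $Q\geq2C_0$ be arbitrary.
Choose an element of $\Gamma$ whose argument is within $1/(2Q)$ of $\theta$.
Some positive integer multiple $x$ of it satisfies $Q\leq|x|/2^j\leq2Q$ for some $j\geq0$.
By induction on $l\leq j$, the iterate $\mathsf h^l(x)$ lies in $\Gamma$ and is within $C_0$ of $x/2^l$; in particular its modulus is at least $C_0$.
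The point $x/2^j$ is within distance $1$ of the ray.
So $\mathsf h^j(x)$ lies in $\Gamma_\theta$, and its modulus is at least $Q-C_0$.
\end{proof}

\subsection{Leaving the half-plane}
Let $k\geq2$, and let $Y$ be a network with $P(Y)\neq0$ and with marked vertices $s,u_1,\ldots,u_k$. Write
\[
R^*(Y):=R_Y\Big(\one_s-\frac1k\sum_{i=1}^k\one_{u_i}\Big).
\]
Given $x,x'\in\C$, we define the \emph{extension} $Y^+$ by adding new vertices $u_i'$ and $v_i$ for $1\leq i\leq k$, together with
\begin{itemize}
\item the edges $u_iu_i'$, of resistance $x$;
\item the edges $u_i'v_i$, of resistance $x'$;
\item the path $v_1v_2\cdots v_k$, whose edges have resistance $r$.
\end{itemize}
The marked vertices of $Y^+$ are $s,u_1',\ldots,u_k'$.

\begin{lemma}\label{l:extension}
Fix $Y$, and let $x\to\infty$ in such a way that $x/(x+x')$ converges to a complex number $\zeta\neq0$. Then eventually $P(Y^+)\neq0$, and
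\[
R^*(Y^+)=R^*(Y)+\frac xk-\kappa_k(\zeta)+o(1),\qquad
\kappa_k(\zeta):=\frac{k-1}{2k}\Big(\zeta^2+\frac{2\zeta(1-\zeta)}k\Big).
\]
\end{lemma}

\begin{proof}
Put $d:=x+x'$ and $z:=x/d$.
We apply Lemma~\ref{l:contract} with $L=|x|$.
The parts are $Y$, the path $v_1\cdots v_k$, and the single vertices $u_i'$.
Shrinking the first two parts to vertices $s$ and $v$ gives $G_0=K_{2,k}$.
Since $\overline P(G_0)=kd^{k-1}$ and $d/x\to1/\zeta$, the hypothesis of that lemma holds.

The current is $1/k$ on each edge $u_iu_i'$ and zero on each edge $u_i'v_i$.
So the part $Y$ contributes $R^*(Y)$, and the other parts contribute zero.
It remains to compute $R_{G_0}(\xi)$ for $\xi=\one_s-\frac1k\sum_i\one_{u_i'}$.

In a connected subgraph of $G_0$, every $u_i'$ keeps at least one edge and some $u_i'$ keeps both.
Thus $P(G_0)=(1+d)^k-d^k$.
A subgraph with two components is of one of two kinds.
Either one $u_i'$ is isolated and the rest is connected, or every $u_i'$ keeps exactly one edge.
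Sorting the second kind by the number $j$ of vertices attached to $v$, we get
\[
S_{G_0}(\xi)=\frac{xx'}k\big((1+d)^{k-1}-d^{k-1}\big)+\sum_{j=0}^k\binom kjx^j(x')^{k-j}\frac{j^2}{k^2}.
\]
The last sum equals $d^k\big(z^2+z(1-z)/k\big)$. Therefore
\begin{align*}
R_{G_0}(\xi)
&=\frac{(k-1)z(1-z)}{k^2}\Big(d-\frac12\Big)
+\Big(z^2+\frac{z(1-z)}k\Big)\Big(\frac dk-\frac{k-1}{2k}\Big)+O(1/|d|)\\
&=\frac xk-\kappa_k(z)+O(1/|d|).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:roots}]
For small $a>0$, let $\zeta:=ae^{i\theta}/(ae^{i\theta}+x_0)$.
By Lemma~\ref{l:functional} we can fix $a$ so small that $\Lambda(-\zeta^2)>0$.
Since $\kappa_k(\zeta)\to\zeta^2/2$ as $k\to\infty$, we can then fix $k\geq2$ such that
\[
2\delta:=\Lambda(-\kappa_k(\zeta))-\frac{C_0+1}k>0 .
\]

Let $Y_0$ be the path $su_1\cdots u_k$, with all resistances equal to $r$.
We construct $Y_1,Y_2,\ldots$ in turn.
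Given $Y_j$, let $Y_{j+1}$ be its extension with $x\in\Gamma_\theta$ and $x':=\lceil|x|/a\rceil\,x_0\in\Gamma$.
By Lemma~\ref{l:ray} we may let $x\to\infty$ within $\Gamma_\theta$, and then $x/(x+x')\to\zeta$.
By Lemma~\ref{l:extension}, a sufficiently large $x$ gives $P(Y_{j+1})\neq0$ and
\begin{equation}\label{eq:gain}
\Lambda(R^*(Y_{j+1}))\geq\Lambda(R^*(Y_j))+\delta .
\end{equation}

Now take a second copy of $Y_0$, and call its first vertex $t$.
Join its vertices $u_1,\ldots,u_k$ to the corresponding marked vertices of $Y_j$, by $k$ edges of resistance $x\in\Gamma_\theta$.
The resulting network $D_j$ is simple and subcubic, and $s$ and $t$ have degree one in it.
Apply Lemma~\ref{l:contract} with $Y_j$ and the new copy of $Y_0$ as the two parts.
As $x\to\infty$,
\begin{align*}
R_{D_j}(s,t)&=\frac{x^k}{(1+x)^k-x^k}+R^*(Y_j)+R^*(Y_0)+o(1)\\
&=\frac xk-\frac{k-1}{2k}+R^*(Y_j)+R^*(Y_0)+o(1).
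\end{align*}
By \eqref{eq:gain}, a sufficiently large $x\in\Gamma_\theta$ gives $\Lambda(R_{D_j}(s,t))\geq j\delta-C_1$, where $C_1$ does not depend on $j$.
This is positive for large $j$.

On the other hand, every resistance in $D_j$ belongs to $\Gamma$.
Replace each edge by a gadget with that value.
By the substitution rule, the result is a gadget with value $R_{D_j}(s,t)$.
So $R_{D_j}(s,t)\in\Gamma$, which contradicts $\Lambda\leq0$ on $\Gamma$.
\end{proof}

\section{Concluding remarks}\label{s:questions}

We close with three problems that our arguments do not resolve.

The graphs in Theorem~\ref{t:correlation} are large, and we have made no attempt to estimate the constant $q_0$ in Corollary~\ref{c:cluster}.
Our proof says nothing about $q$ close to $1$.

\begin{question}
Is there a $q\in(0,1)$ such that $\phi_{G,p,q}$ satisfies \eqref{eq:nc} for all $G$ and all $p$?
\end{question}

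Kahn~\cite{Kahn} and Grimmett and Winkler~\cite{GW} also conjectured \eqref{eq:nc} for the uniform spanning forest, that is, for a uniformly chosen acyclic set of edges.
Planar duality exchanges forests with connected subgraphs.
Our graphs contain large complete minors, so they do not disprove this conjecture.

\begin{question}
Does $\mu_{G,p}$ satisfy \eqref{eq:nc} for every planar graph $G$?
\end{question}

The gadgets of Section~\ref{s:roots} are not planar either, since they contain $K_{3,k}$ as a minor.
The counterexamples of Royle and Sokal~\cite{RS} include planar graphs, but their roots lie only slightly outside the disc $|1-p|\leq1$.

\begin{question}
Are the roots of the reliability polynomials of planar graphs bounded?
\end{question}

\begin{thebibliography}{99}

\bibitem{BPR} F.~Bencs, C.~Piombi, and G.~Regts, \emph{On the complex zeros and the computational complexity of approximating the reliability polynomial}, preprint, 2025.

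\bibitem{BH} P.~Br\"and\'en and J.~Huh, \emph{Lorentzian polynomials}, Ann. of Math. \textbf{192} (2020), 821--891.

\bibitem{BC} J.~I. Brown and C.~J. Colbourn, \emph{Roots of the reliability polynomial}, SIAM J. Discrete Math. \textbf{5} (1992), 571--585.

\bibitem{BM} J.~I. Brown and L.~Mol, \emph{On the roots of all-terminal reliability polynomials}, Discrete Math. \textbf{340} (2017), 1287--1299.

\bibitem{Buys} P.~Buys, \emph{Density of reliability roots of simple graphs in the unit disk}, preprint, 2026.

\bibitem{Chan} S.~H. Chan, \emph{Abelian sandpile model and Biggs-Merino polynomial for directed graphs}, J. Combin. Theory Ser. A \textbf{154} (2018), 145--171; arXiv:1412.4837.

\bibitem{Gri} G.~R. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.

\bibitem{GW} G.~R. Grimmett and S.~N. Winkler, \emph{Negative association in uniform forests and connected graphs}, Random Structures Algorithms \textbf{24} (2004), 444--460.

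\bibitem{Kahn} J.~Kahn, \emph{A normal law for matchings}, Combinatorica \textbf{20} (2000), 339--391.

\bibitem{KW} A.~Kassel and D.~B. Wilson, \emph{The looping rate and sandpile density of planar graphs}, Amer. Math. Monthly \textbf{123} (2016), 19--39.

\bibitem{Mer} C.~Merino L\'opez, \emph{Chip firing and the Tutte polynomial}, Ann. Comb. \textbf{1} (1997), 253--259.

\bibitem{Pem} R.~Pemantle, \emph{Towards a theory of negative dependence}, J. Math. Phys. \textbf{41} (2000), 1371--1390.

\bibitem{RS} G.~Royle and A.~D. Sokal, \emph{The Brown--Colbourn conjecture on zeros of reliability polynomials is false}, J. Combin. Theory Ser. B \textbf{91} (2004), 345--360.

\bibitem{SW} C.~Semple and D.~Welsh, \emph{Negative correlation in graphs and matroids}, Combin. Probab. Comput. \textbf{17} (2008), 423--435.

\bibitem{SeW} P.~D. Seymour and D.~J.~A. Welsh, \emph{Combinatorial applications of an inequality from statistical mechanics}, Math. Proc. Cambridge Philos. Soc. \textbf{77} (1975), 485--495.

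\bibitem{Sok01} A.~D. Sokal, \emph{Bounds on the complex zeros of (di)chromatic polynomials and Potts-model partition functions}, Combin. Probab. Comput. \textbf{10} (2001), 21--77.

\bibitem{Sok04} A.~D. Sokal, \emph{Chromatic roots are dense in the whole complex plane}, Combin. Probab. Comput. \textbf{13} (2004), 221--261.

\bibitem{Wag00} D.~G. Wagner, \emph{Zeros of reliability polynomials and $f$-vectors of matroids}, Combin. Probab. Comput. \textbf{9} (2000), 167--190.

\bibitem{Wag08} D.~G. Wagner, \emph{Negatively correlated random variables and Mason's conjecture for independent sets in matroids}, Ann. Comb. \textbf{12} (2008), 211--239.

\bibitem{Wil} D.~B. Wilson, \emph{Generating random spanning trees more quickly than the cover time}, Proc. 28th ACM Symposium on Theory of Computing (1996), 296--303.

\end{thebibliography}

\end{document}
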